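\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hmu}{\widehat{\mu}}

\title{Curves on low degree hypersurfaces\\ without the circle method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hase-Liu proved by the circle method that maps of large degree from a fixed
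curve to a smooth hypersurface of low degree form an irreducible space of the
expected dimension. We give a short proof by counting dimensions over $\C$. A
rank two bundle and a Wronskian show that the defining equations have few
critical points, and Serre's normality criterion then gives irreducibility. The
argument covers the whole range of Hase-Liu's theorem, and it needs only
quadratically many variables in terms of the degree of the hypersurface.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X\subset\PP^n$ is a smooth complex hypersurface of degree $d\ge2$,
and $C$ is a smooth connected projective complex curve of genus $g$. Deformation
theory predicts that the scheme $\Mor_e(C,X)$ of degree $e$ morphisms $C\to X$
has dimension
\[
\mu=(n+1)(e+1-g)-de-2+2g.
\]

For rational curves on a general hypersurface, this prediction has been studied
geometrically by Harris, Roth, and Starr \cite{HRS} and by Riedl and Yang
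\cite{RY}. Browning and Vishe \cite{BV} treated every smooth hypersurface with
$n$ exponentially large in $d$, by counting points over finite fields with the
circle method. Hase-Liu \cite{HL24} extended their theorem to positive genus.
The purpose of this note is to prove his result without counting points.

We obtain it in the following form.

\begin{thm}\label{thm:main}
Let $g\ge0$ and $e\ge1$, and suppose that
\begin{equation}\label{eq:hyp}
(n+1)\bigl(e+1-(d+1)g\bigr)>2d(d-1)(e+1).
\end{equation}
Then $\Mor_e(C,X)$ is non-empty and irreducible of dimension $\mu$.
\end{thm}

All six cases of Theorem 1 of \cite{HL24} follow.

\begin{cor}[Hase-Liu]\label{cor:HL}
The scheme $\Mor_e(C,X)$ is irreducible of dimension $\mu$ whenever
$n\ge2^d(d-1)+1$, $g\ge1$, and $e$ is at least the number in this table:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
 & g=1 & g\ge2\\ \hline
d=2 & 14 & \frac{35}{2}g-\frac{15}{2}\\
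d=3 & 45 & \frac{170}{3}g+\frac{32}{3}\\
d\ge4 & 2^d(d-1)^2+1 &
2^{d-1}(d-1)^2(3g+1)+d\left\lceil\frac{3g-1}{2}\right\rceil
+\left\lfloor\frac{g-1}{2}\right\rfloor
\end{array}
\]
\end{cor}

\begin{rem}
Inequality \eqref{eq:hyp} holds if $n+1\ge3d(d-1)$ and $e\ge3(d+1)g$. If only
$n\ge2d(d-1)$, it still holds for all large $e$, and for all $e$ when $g=0$.
\end{rem}

\begin{rem}
Our proof uses characteristic zero, in Lemma \ref{lem:wronskian}. The method of
\cite{HL24} also works in characteristic $p>d$, and the application to Fujita
invariants given there passes through that case. We do not reprove these further
results.
\end{rem}

The earlier proofs known to us all rely on some form of the circle method. The
one in \cite{HL24} combines spreading out, the Weil conjectures, an evaluation
of the major arcs, Weyl differencing, and a shrinking lemma for vector bundles.
Burel \cite{Burel} recently proved a motivic refinement for large $e$, also with
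$n$ exponential in $d$. In another direction, Pugin \cite{Pugin} and Sawin
\cite{Sawin} replaced Weyl differencing by Katz's bound for an exponential sum
in terms of a singular locus.

The closest work to ours is Hase-Liu's function field Birch theorem \cite{HL26},
which follows this second route. Proposition 10 there bounds the singular loci
for $C=\PP^1$, using the pivots of a Hankel matrix and a weighted degeneration,
and it leads to the same threshold $2d(d-1)$. Our Lemma \ref{lem:gradient} is a
characteristic zero counterpart of that bound. Mishra \cite{Mishra} reports
forthcoming work of Hase-Liu, based on \cite{HL26}, that treats morphism spaces
in a quadratic range. We have not seen that work and claim no priority for the
quadratic range. Our contribution is the direct proof.

Here is the idea. As in \cite{HL24}, we fix a line bundle $L$ of degree $e$ and
regard the equation $f$ of $X$ as a polynomial map
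\[
H^0(C,L)^{n+1}\to H^0(C,L^d).
\]
At a critical point $x$ of this map, all the sections $\partial_jf(x)$ lie in a
subspace $W_\alpha\subset H^0(C,L^{d-1})$ determined by a non-zero functional
$\alpha$ on the target. If $x$ has no base point, a rank two bundle shows that
$W_\alpha$ has codimension at least about $e$. No non-zero section in $W_\alpha$
vanishes to high order at a general point of $C$, and this confines $x$ to a set
of codimension at least about $(n+1)e/(d-1)$. There are about $de$ parameters
for $\alpha$ and about $de$ equations. So once $(n+1)/(d-1)>2d$ and $e$ is
large, these critical points are too few to fill a component of the zero fiber,
or even a divisor in it. An induction on $e$ deals with base points.

Several ingredients are borrowed. The bound on $W_\alpha$ is a variant of
Green's $H^0$ lemma (Section 4.e of \cite{Green}), and we prove it with an
extension, in the manner of Green and Lazarsfeld \cite{GL}. Functionals are also
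interpreted as extensions in Section 6 of \cite{HL24}. Controlling a parameter
space through its obstructed locus is a familiar strategy, used for instance by
Beheshti and Riedl \cite{BR} for linear subspaces of hypersurfaces. The proof
below does not depend on any of these papers. It uses Riemann--Roch, Serre
duality, elementary dimension theory, and two textbook results that are stated
where they are needed.

\section{Reduction to a fixed line bundle}

In this section we reduce Theorem \ref{thm:main} to a statement about an affine
cone.

\begin{notation}
Let $f\in\C[x_0,\dots,x_n]$ be an equation for $X$. For a line bundle $L$ on
$C$, write $L^k$ for its $k$th tensor power and put $V_L=H^0(C,L)^{n+1}$. Let
\[
M_L=\{x\in V_L: f(x)=0\text{ in }H^0(C,L^d)\},
\]
with the scheme structure given by these equations. A \emph{base point} of
$x\in V_L$ is a point of $C$ at which all the entries of $x$ vanish. Finally,
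put
\[
\hmu(e)=(n+1)(e+1-g)-(de+1-g),
\]
so that $\mu=\hmu(e)-1+g$.
\end{notation}

If $\deg L=e\ge2g$, then Riemann--Roch gives $\dim V_L=(n+1)(e+1-g)$ and
$h^0(C,L^d)=de+1-g$. Thus $\hmu(e)$ is the number of variables minus the number
of equations.

\begin{thm}\label{thm:cone}
Under the hypotheses of Theorem \ref{thm:main}, let $L$ be any line bundle of
degree $e$. Then $M_L$ is normal and irreducible of dimension $\hmu(e)$, and the
tuples without base points form a dense open subset of it.
\end{thm}

We also need the standard lower bound from deformation theory (Theorem 2.6 of
\cite{Debarre}): since $X$ is smooth, every irreducible component of
$\Mor_e(C,X)$ through a morphism $\varphi$ has dimension at least
\[
\chi(C,\varphi^*T_X)=(n+1-d)e+(n-1)(1-g)=\mu.
\]

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:cone}]
Consider the morphism $\pi\colon\Mor_e(C,X)\to\Pic^e(C)$ sending $\varphi$ to
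$\varphi^*\OO_X(1)$. The tuples in $M_L$ without base points map onto
$\pi^{-1}(L)$, and the fibers of this map are the orbits of scaling by
$\C^\times$. So every fiber of $\pi$ is non-empty and irreducible of dimension
$\hmu(e)-1=\mu-g$. As $\Pic^e(C)$ is irreducible of dimension $g$, we get
$\dim\Mor_e(C,X)\le\mu$.

Let $Y$ be an irreducible component. By the lower bound, $\dim Y=\mu$, so $Y$
dominates $\Pic^e(C)$. Each non-empty fiber of $\pi|_Y$ has dimension at least
$\mu-g$, and is therefore a whole fiber of $\pi$. Hence $Y$ contains
$\pi^{-1}(U)$ for some dense open $U\subset\Pic^e(C)$. It follows that any two
components share a non-empty open subset, so they coincide.
\end{proof}

\section{Critical points and rank two bundles}

In this section and the next, $L$ is a line bundle of degree $e\ge2g$, and we do
not assume \eqref{eq:hyp}.

\begin{notation}
Call $x\in V_L$ \emph{critical} if the differential of
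$f\colon V_L\to H^0(C,L^d)$ at $x$, namely
\[
(y_0,\dots,y_n)\mapsto\sum_{j=0}^n\partial_jf(x)\,y_j,
\]
is not surjective. For $\alpha\in H^0(C,L^d)^\vee$, put
\[
W_\alpha=\{u\in H^0(C,L^{d-1}):\alpha(uy)=0\text{ for all }y\in H^0(C,L)\}.
\]
\end{notation}

Thus $x$ is critical if and only if there is some $\alpha\ne0$ such that
$\partial_jf(x)\in W_\alpha$ for all $j$.

Since $X$ is smooth, Euler's identity shows that the partial derivatives of $f$
vanish simultaneously only at the origin of $\C^{n+1}$. Consequently,
\begin{equation}\label{eq:smooth}
\text{the common zeros of }\partial_0f(x),\dots,\partial_nf(x)\text{ on }C
\text{ are the base points of }x.
\end{equation}
In particular, a critical tuple without base points gives rise to a base point
free linear system $W_\alpha$. Such a system cannot be large.

\begin{lem}\label{lem:ranktwo}
If $\alpha\ne0$ and $W_\alpha$ is base point free, then
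$\dim W_\alpha\le(d-2)e+2g$.
\end{lem}

\begin{proof}
By Serre duality,
\[
H^0(C,L^d)^\vee\cong H^1(C,\omega_C\otimes L^{-d})
\cong\Ext^1(L^{d-1},\omega_C\otimes L^{-1}),
\]
so $\alpha$ is the class of a non-split extension
\[
0\to\omega_C\otimes L^{-1}\to E\to L^{d-1}\to0.
\]
The connecting map
$H^0(C,L^{d-1})\to H^1(C,\omega_C\otimes L^{-1})\cong H^0(C,L)^\vee$ is cup
product with this class. Up to sign, it sends $u$ to the functional
$y\mapsto\alpha(uy)$. Hence $W_\alpha$ is the image of $H^0(C,E)$.

Choose two sections in $W_\alpha$ with no common zero and lift them to $E$. The
lifts generate a subsheaf $G\subset E$ that surjects onto $L^{d-1}$. If $G$ had
rank one, it would be a line bundle, and the surjection $G\to L^{d-1}$ would be
an isomorphism splitting the extension. So $G\cong\OO_C^{\oplus2}$, and $E/G$ is
a torsion sheaf of length $\deg E=(d-2)e+2g-2$. Therefore
\[
\dim W_\alpha\le h^0(C,E)\le h^0(C,G)+h^0(C,E/G)=(d-2)e+2g.\qedhere
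\]
\end{proof}

\section{Bounding the critical locus}

We now bound the set of tuples whose gradient lies in a given subspace. The tool
is the following classical fact.

\begin{lem}\label{lem:wronskian}
Let $W$ be a $k$-dimensional space of sections of a line bundle on $C$. There is
a point $P\in C$ at which no non-zero element of $W$ vanishes to order $k$ or
more.
\end{lem}

\begin{proof}
We may assume $k\ge1$. Trivialize the bundle on a small disc with coordinate
$t$, and choose a basis $u_j=t^{a_j}+\cdots$ of $W$ with $a_1<\dots<a_k$. The
Wronskian $\det\bigl(u_j^{(i-1)}\bigr)_{1\le i,j\le k}$ has leading coefficient
$\prod_{i<j}(a_j-a_i)\ne0$. Take for $P$ any point where it does not vanish.
\end{proof}

\begin{lem}\label{lem:gradient}
For any subspace $W\subset H^0(C,L^{d-1})$, the closed cone
\[
Z=\{x\in V_L:\partial_jf(x)\in W\text{ for all }j\}
\]
has dimension at most $(n+1)s$, where $s=\lceil\dim W/(d-1)\rceil$.
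\end{lem}

\begin{proof}
Choose $P$ as in Lemma \ref{lem:wronskian}. Suppose that every entry of $x\in Z$
vanishes to order at least $s$ at $P$. Each $\partial_jf$ is homogeneous of
degree $d-1$, so $\partial_jf(x)\in W$ vanishes at $P$ to order at least
$(d-1)s\ge\dim W$. Hence $\partial_jf(x)=0$ for all $j$, and $x=0$ by
\eqref{eq:smooth}.

Thus $(n+1)s$ linear equations cut $Z$ down to the origin. Every irreducible
component of a cone contains the origin, so $\dim Z\le(n+1)s$.
\end{proof}

Combining this with Lemma \ref{lem:ranktwo} gives the main estimate. Put
\[
\beta(e)=(n+1)\,\frac{(d-2)(e+1)+2g}{d-1}+d(e+1).
\]

\begin{prop}\label{prop:critical}
The critical tuples in $V_L$ without base points form a set of dimension at most
$\beta(e)$.
\end{prop}

\begin{proof}
This set is the projection to $V_L$ of the locally closed set
\[
I=\{(x,[\alpha]): x\text{ has no base point, and }
\partial_jf(x)\in W_\alpha\text{ for all }j\}.
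\]
Here $[\alpha]$ ranges over the lines in $H^0(C,L^d)^\vee$, which form a
projective space of dimension $de-g$. If the fiber of $I$ over $[\alpha]$ is
non-empty, then $W_\alpha$ is base point free by \eqref{eq:smooth}. Lemmas
\ref{lem:ranktwo} and \ref{lem:gradient} then bound the dimension of this fiber,
and we obtain
\[
\dim I\le(n+1)\left\lceil\frac{(d-2)e+2g}{d-1}\right\rceil+de-g\le\beta(e).
\]
The last step uses $\lceil a/(d-1)\rceil\le(a+d-2)/(d-1)$ for integers $a$.
\end{proof}

\section{Completing the proof}

It remains to account for base points. Let $\Sigma_L\subset M_L$ be the closed
set of tuples that are critical or have a base point. If $\deg L=e\ge2g$, the
Jacobian criterion shows that $M_L$ is smooth of dimension $\hmu(e)$ at every
point outside $\Sigma_L$.

\begin{prop}\label{prop:induction}
Suppose $n\ge d+2$. For every line bundle $L$ of degree $e\ge2g-1$,
\[
\dim\Sigma_L\le\max\bigl(\beta(e),\hmu(e)-2\bigr)
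\quad\text{and}\quad
\dim M_L\le\max\bigl(\beta(e),\hmu(e)\bigr).
\]
\end{prop}

\begin{proof}
We induct on $e$. For $e=2g-1$, both bounds hold because
\[
\dim V_L=(n+1)g\le2g(n+1+d)=\beta(2g-1).
\]
Let $e\ge2g$. The tuples in $M_L$ with a base point at a given $P\in C$ form a
copy of $M_{L(-P)}$. As $P$ varies in a curve, the induction hypothesis shows
that the tuples with some base point form a set of dimension at most
\[
1+\max\bigl(\beta(e-1),\hmu(e-1)\bigr)\le\max\bigl(\beta(e),\hmu(e)-2\bigr).
\]
Here we used $\beta(e)-\beta(e-1)\ge d$ and $\hmu(e)-\hmu(e-1)=n+1-d\ge3$. The
rest of $\Sigma_L$ has dimension at most $\beta(e)$ by Proposition
\ref{prop:critical}. This proves the first bound. The second follows, since
$M_L$ has dimension $\hmu(e)$ at every point outside $\Sigma_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Inequality \eqref{eq:hyp} forces $e\ge(d+1)g\ge2g$ and $n\ge2d(d-1)\ge d+2$. It
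also gives
\[
\hmu(e)-\beta(e)=(n+1)\,\frac{e+1-(d+1)g}{d-1}-(2de+d+1-g)>d-1+g\ge1.
\]
Dimensions are integers, so Proposition \ref{prop:induction} yields
\[
\dim\Sigma_L\le\hmu(e)-2\quad\text{and}\quad\dim M_L\le\hmu(e).
\]
On the other hand, $M_L$ contains the origin and is cut out of $V_L$ by
$\dim V_L-\hmu(e)$ equations. Hence it is a complete intersection of pure
dimension $\hmu(e)$, and it is smooth outside the subset $\Sigma_L$ of
codimension at least two.

By Serre's criterion, a local complete intersection in a smooth variety is
normal if it is regular in codimension one (Proposition II.8.23 of
\cite{Hartshorne}). So $M_L$ is normal, and its irreducible components are
pairwise disjoint. But $M_L$ is a cone, so they all contain the origin. Thus
$M_L$ is irreducible. The tuples with a base point form a closed subset of
$\Sigma_L$, so the others form a dense open subset of $M_L$.
\end{proof}

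This proves Theorem \ref{thm:main}. We finish by comparing the numerical ranges.

\begin{proof}[Proof of Corollary \ref{cor:HL}]
It is enough to check that
\begin{equation}\label{eq:simple}
n+1\ge3d(d-1)\quad\text{and}\quad e\ge3(d+1)g.
\end{equation}
Indeed, the second inequality gives $e+1-(d+1)g>\frac23(e+1)$, and multiplying
by the first gives \eqref{eq:hyp}.

For $d=2$, the hypotheses give $n\ge5$ and $e\ge9g$. For $d=3$, they give
$n\ge17$ and $e\ge12g$. In both cases this is \eqref{eq:simple}. For $d\ge4$, we
have $2^d\ge3d$, so
\[
n+1>2^d(d-1)\ge3d(d-1)\quad\text{and}\quad
e\ge2^d(d-1)^2g\ge3(d+1)g.\qedhere
\]
\end{proof}

\end{document}
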